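# Local uniformization of valuations of transcendence defect one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local uniformization in characteristic $p$, in every dimension and without extending the function field, for all valuations of transcendence defect at most one with separable residue field. The corresponding theorem was known for transcendence defect zero, that is, for Abhyankar valuations. The proof also gives henselian rationality over Abhyankar fields of rank one, and shows that certain valuation rings of arbitrary transcendence defect are filtered colimits of smooth algebras.

## 1. Introduction

Throughout, $k$ is a field of characteristic $p>0$. Valuations are trivial on $k$ and are written multiplicatively. For a valued field $F$ we write $O_F$, $\mathfrak m_F$, $\widetilde F$, $F^h$ and $F^a$ for its valuation ring, maximal ideal, residue field, henselization and algebraic closure. In rank one, $\widehat F$ is its completion. A *function field* is a finitely generated extension of $k$. The *transcendence defect* is
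$$D(F)=\operatorname{trdeg}_kF-\operatorname{trdeg}_k\widetilde F-\dim_{\mathbb Q}(|F^\times|\otimes\mathbb Q).$$
It is nonnegative, does not increase on passing to a subfield, and is unchanged by algebraic extensions. The field is *Abhyankar* if $D(F)=0$.

Call $F$ *residually separable* if $\widetilde F/k$ is separable. This is automatic if $k$ is perfect. By [MB, Cor. 3.2.3], it implies that $F$ and the residue fields of all coarsenings of the valuation are separable over $k$.

A *chart* of a valued function field $F$ is a regular local ring, essentially of finite type over $k$, with fraction field $F$ and dominated by $O_F$, together with a regular system of parameters. If $F$ is residually separable, its charts are essentially smooth over $k$. A *monomial* in a chart is a unit times a product of powers of the parameters. We call $F$ *uniformizable* if every finite subset of $O_F\smallsetminus\{0\}$ consists of monomials in some chart. In that case every model on which the valuation is centered is dominated by a model with regular center.

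### Previous results

Zariski proved local uniformization in characteristic zero. In characteristic $p$ it is known in the following cases.

* Dimension at most three, by Abhyankar and Cossart–Piltant. Uniformizability in our sense follows from [CP] and the embedded resolution of surfaces [CJS].
* Residually separable Abhyankar valuations, by Knaf–Kuhlmann [KK1, Thm. 1.1]; see also [Tem, Tei]. Cutkosky [Cut] treats inseparable residue fields.
* Separable extensions of residually separable Abhyankar fields inside their completions [KK2].

Every valuation acquires a regular center after a finite extension of $F$ [KK2], and the extension can be taken purely inseparable [Tem]. Cutkosky–Mourtada [CM] treat defectless projections, assuming embedded uniformization in lower dimension. Kuhlmann [K1] singled out transcendence defect at most one as a case that might be more tractable. To my knowledge it has remained open in dimension at least four.

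### New results

**Theorem A.** *Every residually separable valued function field with $D(F)\le1$ is uniformizable.*

There is no restriction on the dimension or the rank. The value group and the residue field need not be finitely generated.

**Theorem B.** *Let $F$ be a residually separable function field of rank one with $D(F)=1$ and with finitely generated value group and residue field. Let $u\subset F$ lift a separating transcendence basis of $\widetilde F/k$, and let $t\subset F$ lift a basis of $|F^\times|$. Then $F$ is unramified over $k(u,t,w)$ for some $w\in F$.*

In particular, suppose $F$ is an immediate function field in one variable over a residually separable Abhyankar function field $L$ of rank one. Then $F^h=L(w)^h$. Such henselian rationality was known over tame and separably tame fields [K3], and for split extensions of perfect complete fields (see [Tem]).

Call an extension $F/L$ of rank one function fields *terminal* if it has transcendence degree one, $|F^\times|/|L^\times|$ is torsion, and $\widetilde F/\widetilde L$ is algebraic. Its *index* is $(|F^\times|:|L^\times|)\,[\widetilde F:\widetilde L]\le\infty$.

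**Theorem C.** *Let $k$ be perfect, and let all fields below be function fields of rank one. Call $E$ small if $D(E)\le1$ or $\operatorname{trdeg}E\le3$.*

1. *Let $L$ be small, with $\widehat L/L$ separable. If $F/L$ is terminal, and is purely transcendental or of infinite index, then $F$ is uniformizable.*
2. *Let $F_0\subset\dots\subset F_n=F$ be terminal extensions with $F_0$ small. Suppose that each step has infinite index or satisfies $F_{i+1}\subset\widehat{F_i^a}$. Then $O_F$ is ind-smooth, that is, a filtered colimit of smooth $k$-algebras. In particular this holds whenever $F$ lies in the completed algebraic closure of a small subfield.*
3. *If $D(F)\le2$ or $\operatorname{trdeg}F\le4$, and $\widehat F/F$ is not separable, then $O_F$ is ind-smooth.*

Theorem A has two immediate consequences over imperfect fields.

* A large field $k$ is existentially closed in every function field that has a $k$-rational place with $D\le1$, because a chart provides a smooth rational point. This is the case $D\le1$ of the open hypothesis (R4); see [KK3].
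* A pseudo-complete variety, the notion that motivated [MB], satisfies the valuative criterion for all residually separable function fields with $D\le1$. Otherwise a chart would be centered on the boundary of a compactification. So would its order valuation, which is discrete with separable residue field.

We do not prove local uniformization in general. The main case that our induction misses is a terminal extension of finite index over a non-Abhyankar field.

### Method

As in [KK2, Tem], we regard $F$ as the function field of a curve over a subfield $L$. If the index is infinite, Riemann–Roch shows that a nearby closed point of minimal degree behaves like the zero of a MacLane key polynomial. The valuation then lies in a disc over the residue field $L'$ of that point. The copy of $L'$ that serves as coefficient field of this disc need not contain the original $L$, and this freedom is what avoids extending $F$. If the index is finite, we run a Euclidean algorithm on additive polynomials. It cannot get stuck, because division by $p$ contracts a finitely generated value group.

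## 2. Charts

All function fields in this section are residually separable. A local homomorphism is *local-étale* if it is a localization of an étale one. An extension $F/E$ is *unramified* if $O_E\to O_F$ is local-étale. We use the following consequence of the Galois description of strict henselizations [Ray, Ch. X].

**(E)** If $S_0\to S'$ is local-étale, $S_0$ is a normal domain, and $\operatorname{Frac}S_0\subset F\subset\operatorname{Frac}S'$, then $S'\cap F$ is local-étale over $S_0$ and has fraction field $F$.

**Lemma 2.1.** *Let $E\subset F$ with $E$ uniformizable, and let $y_1,\dots,y_m\in\mathfrak m_F$, with $m\ge0$, be algebraically independent over $E$. Let $A$ be a local ring dominated by $O_F$, with fraction field $F$, that is a localization of an étale $O_E[y]$-algebra.*

*Then any finitely many elements $c\varepsilon y^\alpha$, with $0\ne c\in O_E$ and $\varepsilon\in A^\times$, are monomials in a chart of $F$. This chart can be taken local-étale over $R[y]_{(\mathfrak m_R,y)}$ for a chart $R$ of $E$, with parameters those of $R$ together with $y$. In particular, unramified extensions of uniformizable fields are uniformizable.*

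*Proof.* The ring $O_E$ is the filtered union of the charts $R$ in which the given $c$ are monomials. For $R$ large, the étale algebra descends to $R[y]$, and its localization at the center of the valuation contains the units $\varepsilon$ and generators of $F$. This localization is regular with the stated parameters. It embeds in $F$ because it is a domain algebraic over $R[y]$. ∎

**Lemma 2.2.** *Let $R$ be a regular local ring with given parameters, and let $\iota:R\to O$ be a local homomorphism to a valuation ring that kills no parameter. Consider finitely many Laurent monomials whose images lie in $O$. Then $\iota$ extends to a local homomorphism on a regular local ring $R'$, birational and essentially of finite type over $R$, in which these elements and all monomials of $R$ are monomials.*

This is the principalization of monomial ideals by blowing up strata of a normal crossings divisor [Gow], applied to the ideals generated by each numerator and its denominator.

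The next lemma is a variant of the reduction in [NS].

**Lemma 2.3.** *Let $w$ be a coarsening of the valuation $v$ of $F$, with residue field $F_w$. Suppose that $(F,w)$ is uniformizable, and that so is every function field inside $F_w$ with the valuation induced by $v$. Then $(F,v)$ is uniformizable.*

*Proof.* Let $Z\subset O_v\smallsetminus\{0\}$ be finite. Choose a chart $R_1$ of $(F,w)$, with parameters $y$ and residue field $\kappa$, in which $Z$ consists of monomials. If the induced valuation is trivial on $\kappa$, then $R_1$ is a chart for $v$. Assume it is not.

Write $R_1$ as a localization of a finitely generated subalgebra of $O_v$ containing $y$. This is possible because a generator outside $O_v$ is a unit of $R_1$ and can be replaced by its inverse. The image of this algebra in $\kappa$ lies in a chart $\bar R$ of $\kappa$. Adjoin lifts of generators of $\bar R$ and localize at the center of $v$. We get a local ring $R$ with a prime $\mathfrak p$ such that $R_{\mathfrak p}=R_1$ and $R/\mathfrak p=\bar R$.

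Choose $a\in R\smallsetminus\mathfrak p$ with $a\mathfrak p\subset(y)$. Replacing $y$ by $y/a$, and $R$ by the localization of $R[y/a]$, we may assume $\mathfrak p=(y)$. The maximal ideal of $R$ then has $\dim\bar R+\operatorname{ht}\mathfrak p$ generators. So $R$ is regular, hence essentially smooth. If $u\subset R$ lifts étale coordinates of $\bar R$, then $(u,y)$ are étale coordinates of $R$. The valued field $E=k(u)$ embeds in $\kappa$, so it is uniformizable.

Let $A$ be the localization of $R\otimes_{k[u]}O_E$ at the center of $v$. Then $A/(y)$ is local-étale over $O_E$, so it is a valuation ring with the same value group. Write each $z\in Z$ as $(g/g')y^\alpha$ with $g,g'\in R\smallsetminus\mathfrak p$. Each such $g$ is congruent modulo $(y)$ to $c_g$ times a unit of $A$, with $0\neq c_g\in O_E$.

Choose $0\ne c\in O_E$ with all $c/c_g\in\mathfrak m_E$, and put $y'=y/c\in\mathfrak m_F$. After base change from $O_E[y]$ to $O_E[y']$ and localization, each $g$ is $c_g$ times a unit. Thus $z$ is a unit times $(c_g/c_{g'})c^{|\alpha|}y'^\alpha$. The coefficient lies in $O_E$, by the choice of $c$ if $\alpha\ne0$, and because $z\in O_v$ if $\alpha=0$. Apply Lemma 2.1. ∎

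## 3. Correcting approximate homomorphisms

Let $M$ be a residually separable field of rank one. A $p$-basis $x$ of $M$ will always extend a $p$-basis of $k$. Call it *$C$-orthogonal*, where $C\ge1$, if
$$\Big|\sum_{0\le\alpha_i<p}c_\alpha^px^\alpha\Big|\ \ge\ C^{1-p}\max_\alpha|c_\alpha^px^\alpha|.$$
By iteration, the same inequality holds with $p$ replaced by any power $q$ of $p$.

**Lemma 3.1.** *Suppose that $M$ is a function field whose $k$-derivations are continuous, or that $k$ is perfect and $M$ is the completion of a function field. Then every $p$-basis is $C$-orthogonal for some $C$, and for every $C>1$ some $p$-basis is $C$-orthogonal.*

*Proof.* A $p$-basis of $k$ remains $p$-independent in $\widetilde M$, so its monomials are orthogonal over $M^p$. The extension $M/kM^p$ is finite, and each intermediate field $E$ is closed. Indeed, in the first case $E$ is a common kernel of derivations, and in the second it is finite over the complete field $M^p$.

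Let $x\notin E$ and put $r=\operatorname{dist}(x,E)>0$. Let $\alpha$ be a root of a polynomial $f=\sum f_iX^i\in E[X]$ of degree less than $p$. Since $x^p\in E$, the conjugates of $\alpha$ over $\widehat E$ are equidistant from $x$. Their mean lies in $\widehat E$, so $|x-\alpha|\ge r$. Hence $|x-\alpha|\ge(r/|x|)\max(|x|,|\alpha|)$. Multiplying over the roots gives
$$|f(x)|\ge(r/|x|)^{p-1}\max_i|f_ix^i|.$$
Adjoining the elements of a $p$-basis one at a time proves the first assertion. For the second, translate each $x$ by an element of $E$ so that $|x|/r$ is close to $1$. ∎

Let $\mathcal A$ be a $k$-algebra that is complete for a multiplicative non-archimedean norm, and let $0<\theta<1$. A *$\theta$-homomorphism* is a map $s:M\to\mathcal A$ that is the identity on $k$ and satisfies $\|s(a)\|=|a|$ and
$$\|s(a+b)-s(a)-s(b)\|\le\theta\max(|a|,|b|),\qquad\|s(ab)-s(a)s(b)\|\le\theta|ab|.$$
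These conditions persist if the values $s(a)$, for $a\notin k$, are changed by errors of norm at most $\theta|a|$. A $\theta$-homomorphism extends to $\widehat M$: put $s(a)=s(a')$ for some $a'\in M$ with $|a-a'|\le\theta|a|$.

The next lemma adapts the Teichmüller–Cohen construction of coefficient fields.

**Lemma 3.2.** *Let $s$ be a $\theta$-homomorphism and $x$ a $C$-orthogonal $p$-basis, with $\theta'=\theta C^p<1$. Then there is an isometric $k$-homomorphism $\sigma:\widehat M\to\mathcal A$ with $\sigma(x_i)=s(x_i)$ and $\|\sigma(a)-s(a)\|\le\theta'|a|$ for all $a\in M$.*

*Proof.* Put $\xi_i=s(x_i)$. For each power $q$ of $p$ define
$$s_q\Big(\sum_{0\le\alpha_i<q}a_\alpha^qx^\alpha\Big)=\sum_\alpha s(a_\alpha)^q\xi^\alpha .$$
Then $s_1=s$ and $\|s_p(a)-s(a)\|\le\theta C^{p-1}|a|$. Since $s_{pq}(a)=\sum s_p(a_\alpha)^q\xi^\alpha$, we get $\|s_{pq}(a)-s_q(a)\|\le\theta'^q|a|$. So the $s_q$ converge to a map $\sigma$ that satisfies the stated bound, fixes $k$, and sends $x_i$ to $\xi_i$.

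The additive error of $s_q$ is at most $(\theta C)^q\max(|a|,|b|)$. For products, write $\alpha+\beta=\gamma+q\epsilon$ with $0\le\gamma_i<q$, so that
$$ab=\sum_\gamma\Big(\sum a_\alpha b_\beta x^\epsilon\Big)^qx^\gamma.$$
This shows that the multiplicative error of $s_q$ is at most $(\theta C^2)^q|ab|$. Both errors tend to zero. So $\sigma$ is an isometric homomorphism, and it extends to $\widehat M$. ∎

We will also use the following fact, proved by successive approximation.

**(S)** A closed subgroup of a complete non-archimedean normed group is the whole group if it approximates every element $f$ to within $\theta\|f\|$, for a fixed $\theta<1$.

## 4. Tubes

For a complete field $K$, let $K\langle T/\rho\rangle$ be the completion of $K[T]$ for the norm $\|\sum c_iT^i\|=\max|c_i|\rho^i$. Its units are the elements $c(1+g)$ with $c\in K^\times$ and $\|g\|<1$.

Let $F$ have rank one, let $A$ be a finitely generated $k$-algebra with fraction field $F$, and let $0\ne h\in A$. A *tube for $(A,h)$ over $K$* is a factorization of the inclusion $A\subset\widehat F$ into $k$-homomorphisms
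$$A\longrightarrow\mathcal A=K\langle T/\rho\rangle\overset{\iota}{\longrightarrow}\widehat F,$$
where $h$ becomes a unit of $\mathcal A$, $\iota$ is contractive, and $0<|\iota T|<\rho<1$. Note that $|\iota f|=\|f\|$ for every unit $f$ of $\mathcal A$. The tube is *dense* if the fractions $a/b$, with $a,b\in A$ and $b\in\mathcal A^\times$, are dense in $\mathcal A$.

Let $L\subset F$ be nontrivially valued, with $\operatorname{trdeg}(F/L)=1$. Put $\Omega=\widehat{L^a}$. Let $Y$ be the regular projective curve over $L^h$ with function field $FL^h\subset\widehat F$, and let $\bar Y$ be the smooth projective curve over $L^a$ with function field $FL^a$. The valuation defines a point $y$ of the Berkovich curve $\bar Y_\Omega^{\rm an}$, and $y\notin\bar Y(L^a)$.

If $F/L$ is terminal, then $y$ has type 1 or 4. It therefore has a neighborhood basis of open discs $U$ [Ber, §3.6]. Say that a closed point of $Y$ *meets* $U$ if some point of $\bar Y$ above it lies in $U$. Let $n(U)$ be the least degree over $L^h$ of a closed point meeting $U$.

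**Lemma 4.1.** *If $F/L$ is terminal of infinite index, then $n(U)$ is unbounded as $U$ shrinks.*

*Proof.* For any $N$ we can choose $f_1,\dots,f_N\in F^\times$ that are orthogonal over $L^h$. On a small $U$ they have no zeros or poles. So $|f_i(\bar P)-f_i(y)|<|f_i(y)|$ for every $\bar P\in\bar Y(L^a)\cap U$. The values $f_i(\bar P)$ are then also orthogonal over $L^h$, which gives $n(U)\ge N$. ∎

**Proposition 4.2.** *Let $F/L$ be terminal, with $F$ residually separable. Assume that $F=L(x)$ or that $n(U)$ is unbounded. Assume also that $k$ is perfect, or that every residually separable finite extension of $L$ has continuous $k$-derivations. Then every $(A,h)$ has a dense tube over $\widehat{L'}$, for some residually separable finite valued extension $L'$ of $L$.*

*Proof.* **Choice of the disc.** Fix a closed point $\infty$ of $Y$, of degree $e$. Fix $g\ge0$ such that $\dim H^0(Y,\mathfrak d)\ge\deg\mathfrak d+1-g$ for all divisors $\mathfrak d$, and put $c_0=g+e-1$. If $F=L(x)$, take $e=1$ and $g=0$.

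Let $\Lambda$ be the ring of an affine open subset of the regular curve of $F/L$ that omits the image of $\infty$. Then $H^0(Y,m\infty)\subset\Lambda L^h$ for all $m$. Write generators of the field $L$, and of the $L$-algebra $\Lambda$, as fractions of elements of $A$. Choose $U$ so small that:

* the generators of $A$ and $\Lambda$ have no poles on $U$, so in particular $\infty$ does not meet $U$;
* $h$ and the denominators just chosen have no zeros on $U$;
* $n=n(U)>2c_0$.

Let $P$ be a closed point of degree $n$ meeting $U$, at $\bar P$ say. Let $B$ be the ring of functions in $FL^h$ without poles on $U$.

**Two applications of Riemann–Roch.** Let $m$ be maximal with $me<n$, and put $W=H^0(Y,m\infty)$. Then $\dim W\ge n-c_0>n/2$. The zero divisor of a nonzero element of $W$ has degree less than $n$, so it does not meet $U$. Thus $W\smallsetminus\{0\}\subset B^\times$, and $W$ embeds in the residue field $\kappa(P)$.

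For $a\in\kappa(P)^\times$, the subspaces $W$ and $aW$ of $\kappa(P)$ intersect nontrivially. So $a$ lifts to a ratio $s(a)\in B^\times$ of elements of $W$. We take $s(a)=a$ for $a\in k$.

Next let $m'$ be minimal with $m'e\ge n+g$, and choose $0\ne\varphi\in H^0(Y,m'\infty-P)$. The effective divisor $\operatorname{div}\varphi+m'\infty-P$ has degree at most $c_0<n$, so it does not meet $U$. Hence
$$B/\varphi B=\kappa(P).$$

**The coefficient field.** Choose closed discs $U_0\subsetneq U_1\subsetneq U_2$ in $U$ with $y,\bar P\in U_0$. Write $\|\cdot\|_i$ for their supremum norms, which are multiplicative. Put $\rho=\|\varphi\|_1$ and $\theta=\rho/\|\varphi\|_2$. Since $\varphi(\bar P)=0$, we have $\theta<1$ and $|\varphi(y)|<\rho$. Scaling $\varphi$ by an element of $L$, we may assume $\rho<1$. Let $\mathcal A$ be the completion of $B$ for $\|\cdot\|_1$, and let $\iota:\mathcal A\to\widehat F$ be evaluation at $y$.

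Units of $B$ have constant absolute value on $U$, and $\|f\|_1\le\theta\|f\|_2$ for $f\in\varphi B$. The additive and multiplicative errors of $s$ lie in $\varphi B$. Therefore $s:\kappa(P)\to\mathcal A$ is a $\theta$-homomorphism.

The completion $K$ of $\kappa(P)$ equals $\widehat{L'}$ for a finite extension $L'/L$. The map $\iota s$ induces a $k$-embedding $\widetilde{L'}\to\widetilde F$, so $L'$ is residually separable. Apply Lemmas 3.1 and 3.2 to $M=K$ if $k$ is perfect, and to $M=L'$ otherwise. They give a $k$-homomorphism $\sigma:K\to\mathcal A$ with $\|\sigma(a)-s(a)\|_1\le\theta'|a|$, where $\theta'<1$.

Repeated division by $\varphi$ expands each $f\in B$ as $\sum s(a_i)\varphi^i$. At each step $|f(P)|\le\|f\|_j$ for $j=1,2$. It follows that the $N$-th remainder has norm at most $\theta^N\|f\|_2$ on $U_1$, and that $\|f\|_1=\max|a_i|\rho^i$. Hence the map
$$K\langle T/\rho\rangle\to\mathcal A,\qquad\sum a_iT^i\mapsto\sum\sigma(a_i)\varphi^i,$$
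is isometric. It is surjective by (S). This is the required tube.

**Density.** The fractions $a/b$ form a ring containing $\Lambda$. Since $L$ is dense in $L^h$, the closure of this ring contains $\varphi$, $W$, and the inverses of the nonzero elements of $W$. By the expansion above, the closure is $\mathcal A$. ∎

## 5. From tubes to charts

We fix notation for this section and §8. Let $F$ be residually separable of rank one and transcendence degree $d$, and let $Z\subset O_F\smallsetminus\{0\}$ be finite. Choose a separating transcendence basis $X_1,\dots,X_d$ and a primitive element $X_{d+1}$, all in $\mathfrak m_F\smallsetminus\{0\}$. Let $G$ be their irreducible equation, and put $G'=\partial G/\partial X_{d+1}$. Write each $z\in Z$ as $N_z(X)/Q_z(X)$, with polynomials over $k$. Put
$$H=G'\cdot\prod_iX_i\cdot\prod_{z\in Z}N_zQ_z,\qquad A=k[X]\subset F,\qquad h=H(X).$$
In any tube for $(A,h)$, the $X_i$ and the elements of $Z$ are units of norm at most $1$.

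**Theorem 5.1.** *Let $F/L$ be terminal, with $F$ residually separable, and suppose that $F/L$ is purely transcendental or of infinite index. Suppose that every residually separable finite extension $L'$ of $L$ has continuous $k$-derivations, and that all subfields $k\subset E\subset L'$ with $[L':E]<\infty$ are uniformizable. Then $F$ is uniformizable.*

*Proof.* By Lemma 4.1 and Proposition 4.2, $(A,h)$ has a dense tube $\mathcal A=\widehat{L'}\langle T/\rho\rangle$.

**Algebraic coordinates.** Let $x_1,\dots,x_{d-1}$ be étale coordinates of a chart of $L'$. Then $L'$ is unramified over $E=k(x)$. By density, approximate $x_1,\dots,x_{d-1},T$ closely by fractions $u_i=a_i(X)/b_i(X)$ with $b_i(X)\in\mathcal A^\times$.

Modify the inclusion $L'\subset\mathcal A$ by sending $x_i$ to $u_i$. Lemmas 3.1 and 3.2 give a homomorphism $\widehat{L'}\to\mathcal A$, close to the inclusion, with $x_i\mapsto u_i$. Together with $T\mapsto u_d$ it defines an isometric automorphism of $\mathcal A$, by (S). After this change of coordinates we may assume $(x,T)=u$.

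Consider the system $\Phi(u,X)=0$ of $d+1$ equations
$$G(X)=0,\qquad a_i(X)-u_ib_i(X)=0\quad(1\le i\le d),$$
and put $J=\det(\partial\Phi/\partial X)$. The derivations $\partial_i=\partial/\partial u_i$ extend continuously to $\mathcal A$. Differentiating the system shows that the product of matrices
$$(\partial\Phi/\partial X)\cdot(\partial_1X,\dots,\partial_dX,e_{d+1})$$
has determinant $\pm G'(X)\prod b_i(X)$. So $J(u,X)$ is a unit of $\mathcal A$. Its image in $F$ is then nonzero, so $\iota(u)$ is a separating transcendence basis of $F$. We identify $L'(T)$ with a subfield of $\widehat F$ by means of $\iota$. Then $E(T)=k(u)\subset F$.

**An approximate solution.** Put $\eta=\|JH\|\le1$. Choose $\tilde X\in L'[T]^{d+1}$ with $\|\tilde X-X\|<\eta^2$. For $f$ equal to $J$, $JH$, $N_z$ or $Q_z$ we have
$$f(u,\tilde X)=c_f(1+g_f),\qquad0\ne c_f\in O_{L'},\quad g_f\in L'[T],\quad\|g_f\|<1.$$
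Put $c=c_{JH}$. Then $\|\Phi(u,\tilde X)/c^2\|<1$.

By Lemma 2.1 there is a chart $R'$ of $L'$, local-étale over a chart $R$ of $E$ containing $x$ and with the same parameters, with the following property. All the $c_f$, and all nonzero coefficients of $\tilde X$, $g_f$ and $\Phi(u,\tilde X)/c^2$, are units times Laurent monomials.

Every term of these polynomials has absolute value at most $1$ in $\widehat F$. So do the $c_f$ and the ratios $c_{N_z}/c_{Q_z}$. Apply Lemma 2.2 to $R[T]_{(\mathfrak m_R,T)}$ and the corresponding Laurent monomials. We obtain a chart $S_0$ of $k(u)$. Let $S$ be the localization of $S_0\otimes_RR'$ at the center of the valuation. Then $\tilde X\in S^{d+1}$, each $1+g_f$ is a unit of $S$, and
$$\Phi(u,\tilde X)\in c^2\mathfrak m_S,\qquad J(u,\tilde X)\mid c .$$

**The exact solution.** By Newton's lemma there are a local-étale extension $S'$ of $S$ inside its henselization and a solution $X^*$ of $\Phi=0$ in $S'$ with $X^*\equiv\tilde X\pmod{c\,\mathfrak m_{S'}}$. The ring $S'$ embeds in $O_{\widehat F}$ over $S$. There $X^*$ and $X$ are solutions at distance less than $\eta\le|J|$, so they coincide.

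Hence $k(u)\subset F\subset\operatorname{Frac}S'$. The congruence also shows that each $z\in Z$ is $c_{N_z}/c_{Q_z}$ times a unit of $S'$, and so is a unit times a monomial of $S_0$. By (E), $S'\cap F$ is a chart of $F$ in which $Z$ consists of monomials. ∎

## 6. Proof of Theorem B

By Hensel's lemma, $\widetilde F$ lifts to a subfield $\kappa\subset F^h$ that is finite and separable over $k(u)$. Let $K\subset\widehat F$ be the completion of $\kappa(t_1,\dots,t_r)$. Call $ct^\gamma$, with $c\in\kappa^\times$ and $\gamma\in\mathbb Z^r$, a *term of exponent $\gamma$*. Distinct exponents give distinct absolute values. The elements of $K$ are the convergent sums of terms, and the extension $\widehat F/K$ is immediate. We first show that $\widehat F=\widehat{K(w)}$ for some $w\in\widehat F$.

### 6.1. Passage to the algebraic closure

Use the notation of §4 with $L=k(u,t)$. Let $\mathcal H$ be the completion of $F\Omega$, and put $\delta(f)=\operatorname{dist}(f,\Omega)$. This is a norm on $\mathcal H/\Omega$, and $\delta(f^p)=\delta(f)^p$.

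By the generalized stability theorem [K2], $\kappa(t)$ is defectless. Hence so is its completion $K$ [BGR, §3.6.2]. So every finite extension of $K$ has an orthogonal basis $(e_i)$ containing $1$, made of products of value group representatives and lifts of a residue field basis. Such a basis extends to any larger finite extension. It remains orthogonal over the immediate extension $\widehat F$. Consequently
$$\delta\Big(\sum e_if_i\Big)=\max_i|e_i|\operatorname{dist}(f_i,K)\qquad(f_i\in\widehat F).\tag{1}$$
In particular $\delta=\operatorname{dist}(\cdot,K)$ on $\widehat F$, and a family in $\widehat F$ that is $\delta$-orthogonal over $K$ is $\delta$-orthogonal over $\Omega$.

If $y$ has type 1, then $\mathcal H=\Omega$, and (1) gives $\widehat F=K$. Otherwise $\mathcal H=\widehat{\Omega(T)}$, where $T$ is a coordinate on a disc around $y$, and the distance $\delta(T)>0$ is not attained. Assume this from now on.

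If $|T'-T|<\delta(T)$, then $T'$ also generates $\mathcal H$ topologically. Indeed, factoring rational functions into linear factors shows that the substitution $T\mapsto T'$ moves each $f$ by at most $|f|\,|T'-T|/\delta(T)$, and (S) applies. We call this the *perturbation remark*.

### 6.2. Additive polynomials

The following computation is essentially Kaplansky's [Kap]. Each nonzero polynomial is a unit on all small discs around $y$, and $\Omega[T]$ is dense in $\mathcal H$. Expanding $f\in\Omega[T]$ at the centers of these discs gives
$$\delta(f)=\max_{n\ge1}|f^{[n]}|\,\delta(T)^n,$$
where the $f^{[n]}$ are the Hasse derivatives. In particular $T,T^p,T^{p^2},\dots$ are $\delta$-orthogonal.

Suppose $n$ is not a power of $p$, and let $q$ be its $p$-part. Then $f^{[n]}$ is a nonzero constant multiple of $(f^{[q]})^{[n-q]}$. So the $n$-th entry in the maximum is zero or strictly smaller than the $q$-th. Hence for every $f\in\mathcal H\smallsetminus\Omega$ there is an additive polynomial over $\Omega$ with
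$$\delta\Big(f-\sum_qa_qT^q\Big)<\delta(f).$$
Define $\deg f$ to be the largest $q$ with $|a_q|\delta(T)^q=\delta(f)$. The following properties are immediate.

* $\deg f^p=p\deg f$.
* Elements of distinct degrees are $\delta$-orthogonal.
* A $\delta$-orthogonal family of elements of degree at most $p^N$ has at most $N+1$ members.

Choose $w\in\widehat F\smallsetminus K$ of minimal degree.

**Lemma 6.1.** *For each $z\in\widehat F\smallsetminus K$ there are a term $c$ and a power $q$ of $p$ such that $z-cw^q$ has smaller $\delta$ than $z$, or has the same $\delta$ and smaller degree.*

*Proof.* For large $N$, the $2N+2$ elements $w^{p^i},z^{p^i}$ with $0\le i\le N$ are not $\delta$-orthogonal over $\Omega$. By (1) they are not $\delta$-orthogonal over $K$. So there is an expression
$$\Psi(w,z)=\sum_{i\le m}a_iw^{p^i}+\sum_{i\le n}b_iz^{p^i}$$
whose nonzero summands all have the same $\delta$-value $\mu>0$, while $\delta(\Psi(w,z))<\mu$. We may assume that each nonzero coefficient is a term.

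Both sums must occur, and we take $a_m,b_n\ne0$. The two top summands must have the same degree, so $m\ge n$. Their sum has smaller $\delta$ or smaller degree than they do. If $-a_m/b_n=c^{p^n}$ for a term $c$, this sum equals $b_n(z-cw^{p^{m-n}})^{p^n}$, and the lemma follows. Suppose that no such $c$ exists.

Since $\widehat F/K$ is immediate, we can subtract from $w$ its successive leading terms $w_1,w_2,\dots$. The $|w_j|$ decrease strictly. Their limit is $\delta(w)$, because an element of $K$ has only finitely many terms above any positive size. Define $z_1,z_2,\dots$ in the same way. Consider all the terms
$$a_iw_j^{p^i},\qquad b_iz_j^{p^i}.\tag{2}$$
Their absolute values exceed $\mu$ and tend to $\mu$ as $j\to\infty$.

Choose $b\in K$ with $|\Psi(w,z)-b|<\mu$. Substituting long partial sums of $\sum w_j$ and $\sum z_j$ in $\Psi$ gives elements of $K$ within $\mu+o(1)$ of $b$. So, with finitely many exceptional exponents, the terms (2) of any given exponent sum to zero.

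Call $a_mw_j^{p^m}$ and $b_nz_j^{p^n}$ the *top terms*, and let $\Sigma\subset\mathbb Z^r$ be the infinite set of their exponents. A given exponent carries at most one top term of each kind. These two cannot cancel, since that would give $-a_m/b_n=(z_l/w_j^{p^{m-n}})^{p^n}$. So every nonexceptional $\gamma\in\Sigma$ is also the exponent of a lower term in (2).

Say this term is $a_iw_j^{p^i}$ with $i<m$; the other case is the same. Let $\gamma'\in\Sigma$ be the exponent of $a_mw_j^{p^m}$. Then
$$|t^{\gamma'}|/\mu=(|t^\gamma|/\mu)^{p^{m-i}}>|t^\gamma|/\mu,\qquad\|\gamma\|\le C+\|\gamma'\|/p.$$
Here $\|\cdot\|$ is the Euclidean norm on $\mathbb Z^r$, and $C$ depends only on $\Psi$. List $\Sigma$ as a sequence in order of decreasing $|t^\gamma|$. Then $\gamma'$ precedes $\gamma$, and induction shows that $\Sigma$ is bounded in $\mathbb Z^r$. This is impossible, because $\Sigma$ is infinite. ∎

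This argument plays the role of the optimal approximation property of [DK], which is proved there by local compactness.

### 6.3. Conclusion

Apply Lemma 6.1 repeatedly. For each $z\in\widehat F\smallsetminus K$ we obtain an additive polynomial $\Psi_z$ over $K$ with $\delta(z-\Psi_z(w))<\delta(z)$. Now approximate $T$ by a sum $\sum e_if_i$ and use (1). This gives an additive polynomial $\Psi$ over $\Omega$ with $\delta(T-\Psi(w))<\delta(T)$. Hence $\deg w=1$.

By the perturbation remark, $\mathcal H=\widehat{\Omega(w)}$. So every element of $\widehat F$ is a limit of polynomials in $w$ over $K^a$. Taking components along the basis element $1$ gives $\widehat F=\widehat{K(w)}$.

By (1), the perturbation remark also applies over $K$. So we may replace $w$ by any sufficiently close element of $F$. If $\widehat F=K$, any $w\in F$ will do.

The differentials $du,dt$ are linearly independent in $\Omega_{F/k}$, because the monomials in $u,t$ with exponents less than $p$ are orthogonal over $kF^p$. Add to $w$, if necessary, a small element $\pi^pf$ with $df$ outside their span. Then $du,dt,dw$ form a basis of $\Omega_{F/k}$. So $F$ is separable algebraic over $k(u,t,w)$ and lies in the completion of $\kappa(t,w)$. It therefore lies in $\kappa(t,w)^h$, and is unramified over $k(u,t,w)$. ∎

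## 7. Proofs of Theorems A and C(1)

Let $L'$ be a residually separable Abhyankar function field of rank one. By [KK1, Thms. 1.1 and 3.4], it is uniformizable and its completion is a field of series like $K$ in §6. The derivations $\partial/\partial u_i$ and $t_j\partial/\partial t_j$ act term by term, so all $k$-derivations of $L'$ are continuous. Hence the hypothesis on $L$ in Theorem 5.1 holds whenever $L$ is Abhyankar.

*Proof of Theorem A.* By Lemma 2.3 and induction on the rank, we may assume that $F$ has rank one. Indeed, $D(F)$ is the sum of the transcendence defects of a coarsening and of the induced valuation on its residue field, and both are residually separable. By [KK1] we may assume $D(F)=1$.

Then $F$ is terminal over an Abhyankar subfield. If the index is infinite, apply Theorem 5.1. Otherwise the value group and residue field of $F$ are finitely generated, and by Theorem B, $F$ is unramified over $k(u,t,w)$. This field is uniformizable by Theorem 5.1 with $L=k(u,t)$. So $F$ is uniformizable by Lemma 2.1. ∎

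*Proof of Theorem C(1).* Let $k$ be perfect, and let $M$ be a rank one function field of transcendence degree $m$. Since $\widehat M=\widehat M^pM$, the extension $\widehat M/M$ is separable if and only if $[\widehat M:\widehat M^p]=p^m$. This condition is preserved by finite extensions. When it holds, derivations of $M$ extend to $\widehat M^p$-linear maps on $\widehat M$, so they are continuous. Small fields are uniformizable, by Theorem A and [CP, CJS]. So Theorem 5.1 applies. ∎

## 8. Proofs of Theorems C(2) and C(3)

In this section $k$ is perfect.

**Lemma 8.1.** *Suppose that every $(A,h)$ has a tube, not necessarily dense, over the completion of some field $L'$ with $O_{L'}$ ind-smooth. Then $O_F$ is ind-smooth.*

*Proof.* We use the notation fixed in §5 and a lifting argument in the style of Elkik. It suffices to factor $k[Z]\to O_F$ through a smooth algebra.

Approximate $X$ and each $z\in Z$ in $\mathcal A$, to within $|h|^3$, by polynomials $\tilde X,\tilde z$ over $L'$. Put $\tilde h=H(\tilde X)=c(1+g)$, with $c\in L'$ and $\|g\|<1$. The elements
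$$G(\tilde X),\qquad N_z(\tilde X)-\tilde z\,Q_z(\tilde X)\tag{3}$$
are $c^3$ times polynomials of norm at most $1$.

Any finite set of polynomials of norm at most $1$ lies in an ind-smooth ring that maps to $O_{\widehat F}$ compatibly with $\iota$.

* If $|L'^\times|$ is dense, take $O_{L'}[T/a]$, where $a\in L'$ and $|\iota T|\le|a|\le\rho$.
* If it is discrete, apply Lemma 2.2 to $O_{L'}[T]_{(\mathfrak m,T)}$. The resulting regular ring is ind-smooth by Popescu's theorem.

So we may regard $\tilde X$ and $\tilde z$ as elements of a standard smooth algebra $k[U]/(g_1,\dots,g_s)$ mapping to $O_{\widehat F}$, in which $\tilde h^3$ divides the elements (3). Lift $\tilde X$ and $\tilde z$ to $k[U]$, and put
$$S=k[U,V]/(g_i-\tilde h^3V_i)_{1\le i\le s}.$$
In $S$, the elements (3) are still divisible by $\tilde h^3$. Approximating the image of $U$ by elements of $O_F$ gives a map $S\to O_F$ under which $|\tilde X-X|\le|h|^3$. Since $|h|<1$, the algebra $S$ is smooth at the center of this map.

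Introduce variables $W_i$. Put $X_i'=\tilde X_i+\tilde h^3W_i$ for $i\le d$, and $X'_{d+1}=\tilde X_{d+1}+\tilde h^2W_{d+1}$. Because $G'(\tilde X)$ divides $\tilde h$, Taylor's formula gives
$$G(X')=\tilde h^2G'(\tilde X)\,\Gamma,\qquad\partial\Gamma/\partial W_{d+1}\equiv1\pmod{\tilde h}.$$
The algebra $S[W]/(\Gamma)$ maps to $O_F$ with $X'\mapsto X$, and it is smooth at the center. In its local ring there, $Q_z(X')$ is a unit times $Q_z(\tilde X)$, and it divides $N_z(X')$. This gives the required factorization. ∎

*Proof of Theorem C(2).* We use induction on $n$. The case $n=0$ holds because small fields are uniformizable. The hypothesis is preserved when the top field is replaced by a finite extension. So, with $L=F_{n-1}$, the ring $O_{L'}$ is ind-smooth for every finite extension $L'/L$.

If $n(U)$ is unbounded, apply Proposition 4.2 and Lemma 8.1. By Lemma 4.1, the only remaining case is that $F\subset\Omega$ and $y$ is a limit of points $\bar P_j$ of degree at most some $N$.

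In that case, the values at $\bar P_j$ of any $N+1$ elements of $F$ satisfy a linear relation over $L^h$ whose largest coefficient has absolute value $1$. Letting $j\to\infty$ shows that these elements are linearly dependent over $\widehat L$. So $\widehat F/\widehat L$ is finite.

We claim that every finite extension of $\widehat L$ is isometrically $k$-isomorphic to $\widehat{L'}$ for some finite extension $L'/L$. For separable steps this is Krasner's lemma. Consider a step $\widehat{L_1}(a^{1/p})$ with $a\notin\widehat{L_1}^{\,p}$. Extend $a$ to a $p$-basis, and choose $a'\in L_1$ close to $a$. Lemmas 3.1 and 3.2, together with (S), give an isometric automorphism of $\widehat{L_1}$ sending $a$ to $a'$. So the step is isomorphic to the completion of $L_1(a'^{1/p})$. The claim follows by induction on the degree.

Thus $\widehat F\cong\widehat{L'}$. The constant embedding $A\subset\widehat F\langle T/\rho\rangle$, with $T$ sent to a small nonzero element, is then a tube over $\widehat{L'}$. Lemma 8.1 applies. ∎

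*Proof of Theorem C(3).* We may assume $d=\operatorname{trdeg}F\ge2$. By hypothesis, $\widehat F$ has a $p$-basis with fewer than $d$ elements, and we can choose it in $\mathfrak m_F$. Choose a nontrivially valued subfield $L\subset F$ of transcendence degree $d-1$ containing it.

Then $\widehat F=\widehat F^pL$, so the completion $\mathcal H$ of $F\Omega$ is perfect. The point $y$ cannot have type 2 or 3, since then $\mathcal H$ would have an imperfect residue field or a value group that is not $p$-divisible. It cannot have type 4, since by §6.2 the element $T$ is not a $p$-th power. So $y$ has type 1, and $F\subset\widehat{L^a}$. In particular $F/L$ is terminal and $D(L)=D(F)-1$. Hence $L$ is small, and C(2) applies. ∎
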